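\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor,mdframed,enumitem}
\usepackage[colorlinks,linkcolor=red!50!black,citecolor=green!40!black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=gray!15,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{mddist}{Distribution}
\newenvironment{Distribution}{\begin{mdframed}\begin{mddist}}{\end{mddist}\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omt}{\widetilde{\Omega}}
\newcommand{\KT}{\mathrm{KT}}
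\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\Ex}{\mathbb{E}}

\title{Distributed Symmetry Breaking Needs Many Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $\KT_1$ version of the CONGEST model, each vertex of an $n$-vertex network starts with the identifiers of its neighbors. This knowledge suffices to build a minimum spanning tree with $\Ot(n)$ messages, however dense the network is. It has been open whether a maximal independent set or a maximal matching can be found as cheaply.

\medskip
We show that they cannot. Every randomized algorithm for either problem that runs in polynomially many rounds sends $\Omega(n^{3/2}/\log n)$ messages. So does every constant-factor approximation algorithm for maximum matching or minimum vertex cover. For algorithms that may hash identifiers, the best previous bound was $\Omega(n)$.

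\medskip
Two-party reductions cannot get past $\Ot(n)$ here. We build instead on the way Assadi and Sundaresan hide edges among per-vertex noise in their lower bound for triangle detection. Their noise edges end in leaves, which a bound on messages cannot afford. We let the vertices share their noise neighbors, and we neutralize a small random set of these neighbors by guessing everything that they say.
\end{abstract}

\tableofcontents
\clearpage

%======================================================================
\section{Introduction}\label{sec:intro}

A network is a graph $G$ with $n$ vertices and $m$ edges, and with a processor at each vertex. In the CONGEST model~\cite{Pel00}, the processors work in synchronous rounds and may send one $O(\log n)$-bit message across each incident edge per round. In its $\KT_1$ version~\cite{AGPV90}, a vertex initially knows its own identifier and those of its neighbors. We ask how many messages, in total, are needed in this model to break symmetry, that is, to find a maximal independent set (MIS) or a maximal matching.

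Knowing one's neighbors is powerful, because the two endpoints of an edge can hash it to the same value without talking. When these values are summed over a set of vertices, the edges inside the set cancel~\cite{AGM12}. King, Kutten and Thorup~\cite{KKT15} used this to build a minimum spanning tree (MST) with $\Ot(n)$ messages. Their algorithm circumvents the classical $\Omega(m)$ bound of~\cite{AGPV90} for \emph{comparison-based} algorithms, which may only compare identifiers. Pai, Pandurangan, Pemmaraju and Robinson~\cite{PPPR21} asked whether symmetry breaking can benefit in the same way. The following is known.
\begin{itemize}
\item \emph{Upper bounds.} Some symmetry breaking problems are cheap. One can find a $2$-ruling set~\cite{PPPRR17} or a $(1+\eps)\Delta$-coloring~\cite{PPPR21} with $\Ot(n)$ messages, and a $(\Delta+1)$-coloring with $\Ot(n^{3/2})$ messages~\cite{PPPR21}. For MIS and maximal matching, the best published bound we know of is the $\Ot(m)$ of the classical algorithms~\cite{Lub86,II86}.
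\item \emph{Lower bounds.} Comparison-based algorithms need $\Omega(n^2)$ messages for MIS~\cite{PPPR21}. But the same is true of $(\Delta+1)$-coloring, so this says little about general algorithms. For those, nothing beyond $\Omega(n)$~\cite{PPPR21} was known. See~\cite{DPRS24} for a summary of the open problem.
\end{itemize}

There are two obstacles to a super-linear bound. First, if the vertices are split between two parties, then the parties can find an MIS or a maximal matching with $\Ot(n)$ bits, so two-party reductions are useless. Second, every edge is known to both its endpoints, so multi-party bounds for independent inputs do not apply. We overcome both obstacles.

\begin{result}\label{res:main}
Any $\KT_1$ CONGEST algorithm that runs in $\mathrm{poly}(n)$ rounds and finds an MIS or a maximal matching with probability at least $2/3$ sends $\Omega(n^{3/2}/\log n)$ messages in expectation on some connected $n$-vertex graph.

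For $1\le\alpha\le n^{1/11}$, any such algorithm that finds an $\alpha$-approximate maximum matching or minimum vertex cover sends $\Omega(n^{3/2}/(\alpha^5\log n))$ messages.
\end{result}

Thus none of these problems has an analogue of the algorithm of~\cite{KKT15}, and MIS is polynomially more expensive than MST, $2$-ruling sets and $(1+\eps)\Delta$-coloring. The bound holds even if the identifiers are $1,\ldots,n$, the vertices share random bits, and non-adjacent vertices may exchange messages. Some limit on the rounds is necessary, since with exponentially many rounds every graph problem can be solved with $\Ot(n)$ messages by encoding information in silence~\cite{Rob21}.

Since we allow all-to-all messages, we also get a round lower bound in the \emph{node-capacitated clique}, where each vertex sends and receives $O(\log n)$ messages of $O(\log n)$ bits per round. Augustine et al.~\cite{AGG19} introduced this model and asked for lower bounds in it. They solve MIS and maximal matching in $O((k+\log n)\log n)$ rounds on graphs of arboricity $k$. We show that a polynomial dependence on $k$ is unavoidable.

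\begin{result}\label{res:ncc}
For $\log^5 n\le k\le n$, finding an MIS or a maximal matching with probability at least $2/3$ in $n$-vertex graphs of arboricity at most $k$ takes $\Omega(\sqrt{k}/\log^2 n)$ rounds of the node-capacitated clique.
\end{result}

\paragraph{Technical perspective.}
The same two obstacles arise for the \emph{round} complexity of triangle detection in CONGEST. Assadi and Sundaresan~\cite{AS25} overcame them there and proved an $\Omega(\log\log n)$ lower bound. Their key idea is to treat each vertex as a separate player and to bury its important edges among noise edges drawn for that vertex alone. A vertex reads only its own messages, so it cannot tell which of its edges matter, even though the rest of the network collectively can. We carry this idea over to total communication, where the number of rounds is essentially unlimited.

\paragraph{Our techniques.}
In~\cite{AS25}, each noise edge ends in its own leaf. The number of vertices then grows with the amount of noise, and a message budget that is linear in $n$ pays for reading every edge. We therefore let all vertices draw their noise from one pool of \emph{decoys}. The price is that the decoys know the noise and can help to cancel it.

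Our main step is to pick about $\sqrt n$ random decoys, in the analysis only, and guess their messages. The edges to these decoys then behave like the private noise of~\cite{AS25}. A variant of Razborov's lemma for set disjointness~\cite{Raz92} shows that a vertex with a short transcript cannot rule out most of its potential edges. Finally, in place of the round elimination of~\cite{AS25}, we use a counting argument over transcripts that absorbs the cost of guessing.

\paragraph{Barriers for improvement.}
We do not determine the exact message complexity, and the range between $n^{3/2}$ and $n^2$ is left open here. Our analysis is tight for our distribution, on which $\Ot(n^{3/2})$ bits suffice to find an MIS (Appendix~\ref{app:tight}). A larger exponent therefore needs different instances.

\subsection{Related Work}

\paragraph{Other bounds on messages.}
If the vertices do not know their neighbors, then $\Omega(n^2)$ messages are needed for MIS~\cite{PPPRR17} and for approximate matching and vertex cover~\cite{DPP24}. In $\KT_1$, \cite{DPP24} proves super-linear bounds for exact vertex cover, and for exact and near-exact dominating set and maximum independent set. These problems are hard already for two parties. Its $\KT_1$ bounds for matching and for approximate vertex cover are restricted to comparison-based algorithms. For recent work on MST and on quantum networks, see~\cite{IKM26,DMP26}.

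The closest earlier result is Robinson's $\Omt(n^{1+1/(2t)})$ bound for $(2t-1)$-spanners in $\KT_1$~\cite{Rob21}, which also extends to the node-capacitated clique. It charges a vertex for the many edges that it must single out in its output. This is unavailable to us, as an MIS has one output bit per vertex.

\paragraph{Multi-party communication.}
Tight bounds in the coordinator model are known for set disjointness~\cite{BEOPV13} and approximate matching~\cite{HRVZ17}. In the latter, each edge is given to one player only. Lower bounds with shared edges are known for blackboard protocols with few rounds~\cite{NY19,AKO20,AKZ22}. We borrow from these works, and from~\cite{ANRW15}, the idea of a small shared set of fooling vertices whose messages are too few to matter. The use of a clique to keep such vertices out of an MIS also comes from this line of work~\cite{AKO20,AKZ22}. In our setting \emph{all} the decoys together may send most of the messages, which is why we pass to a random subset of them.

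%======================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$, and $N(v)$ for the neighborhood of $v$. We identify a graph with its set of edges when the vertex set is clear. A \emph{$q$-sample} of a set keeps each element independently with probability $q$. The notations $\Ot$ and $\Omt$ hide polylogarithmic factors. Every $o(1)$ term tends to $0$ as $n\to\infty$, uniformly in the other parameters. Appendix~\ref{app:list} lists our variables, and Appendix~\ref{app:info} states the standard facts we use.

In a distributed algorithm, each vertex outputs whether it is in the independent set or the cover, or the identifier of its mate in the matching. Recall that a maximal matching is a $2$-approximate maximum matching.

\subsection{Model of Communication}

We prove the lower bound in the coordinator model with one player per vertex.

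\paragraph{Players and exchanges.}
Player $v\in[n]$ knows $N(v)$. There is also a coordinator, who has no input. In one \textbf{exchange}, the coordinator chooses a player, sends it one bit, and receives one bit in reply.

\paragraph{Transcripts.}
The \textbf{transcript} $\tau$ lists the exchanges in order, each with its player and its two bits. The \textbf{local transcript} $\tau_v$ is the sequence of pairs of bits in the exchanges with $v$.

\paragraph{Protocols.}
In a deterministic protocol, the transcript so far determines whether the coordinator starts another exchange, with whom, and with which bit. When it stops, the transcript determines its output. The reply of player $v$ is determined by $N(v)$, its local transcript so far, and the bit just received. We take these rules to be defined for all neighborhoods and all histories. The \textbf{cost} of a protocol is its maximum number of exchanges.

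For a local transcript $t$, let $\cA_v(t)$ be the family of all neighborhoods with which $v$, on receiving the coordinator's bits in $t$, gives the replies in $t$. We say that $v$ is \textbf{consistent} with $\tau$ if $N(v)\in\cA_v(\tau_v)$.

\medskip
This model can simulate synchronous networks by skipping over silent rounds, as in~\cite{PPS16,Rob21}.

\begin{lemma}\label{lem:sim}
Consider a deterministic $r$-round algorithm on $n$ vertices, in which any two vertices may exchange messages, and messages and outputs have at most $s$ bits. Suppose that vertices $1,\ldots,k$ are players and that the inputs of all other vertices are fixed. Then the coordinator can learn the outputs of the players with
\[
O\big((k+M)\cdot(s+\log(nr))\big)
\]
exchanges, where $M$ is the number of messages that the players send or receive in the execution.
\end{lemma}
\begin{proof}
The \emph{alarm} of a player is the next round in which it would send a message if it received nothing more, or $\infty$ if there is no such round. The coordinator first collects all alarms. It then goes through the rounds in order, running the other vertices by itself. In round $i$, it collects the messages of the players whose alarm is $i$. It hands every message addressed to a player to that player, together with $i$ and the name of the sender. It then asks the players contacted in this round for their new alarms. All other alarms remain valid. At the end it collects the outputs. Each message, and each player at the start and the end, accounts for $O(s+\log(nr))$ exchanges.
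\end{proof}

%======================================================================
\section{Technical Overview}\label{sec:overview}

This section is informal, and the proofs do not rely on it. We focus on MIS and ignore constant factors.

\subsection{Background I: The Limits of Few-Party Reductions}

Suppose that $k$ parties each hold some of the vertices, with all their edges. They can take turns extending an independent set greedily, and pass on the current set. This yields an MIS with $O(kn)$ bits, and similarly a maximal matching with $O(kn\log n)$ bits. So a proof of an $n^{3/2}$ bound must keep $\Omt(\sqrt n)$ parties apart.

\subsection{Background II: Hiding Edges in Per-Vertex Noise}

The hard instance of~\cite{AS25} consists of a small inner graph and, for each inner vertex, many noise edges to fresh leaves with random identifiers. Two features make it work. The noise of a vertex is \emph{indistinguishable} from its inner edges, because the vertex sees only a list of identifiers. The noise is also effectively \emph{private}, because a leaf can be simulated by its only neighbor. We would like to have both features with only $n$ vertices in total.

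\subsection{Our Approach}

\subsubsection{A Hard Input Distribution}
Most vertices are \emph{principal}, and they are joined by a sparse random \emph{hidden graph} $Y$. The remaining vertices are \emph{decoys} and form a clique. Each principal vertex is adjacent to a random third of the decoys. An MIS has at most one decoy, so it must contain a linear number of principal vertices with no hidden edge among them. If the set of decoys were written on a blackboard, every vertex would recognize its hidden edges at once. With point-to-point messages, however, telling this set to everyone costs $n^2$ bits.

\subsubsection{First Attempt: One Vertex Against the Rest}
A principal vertex $u$ holds a set of identifiers. To find out whether this set contains another principal vertex looks like solving set disjointness against the rest of the network, which should take $\Omega(n)$ bits. But this is false. The decoys collectively know the noise of $u$, so they can produce a short linear sketch of it. Subtracting that from a sketch of $N(u)$ exposes the hidden edges. The noise is indistinguishable, but it is not private.

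\subsubsection{Second Attempt: Ignoring a Few Decoys}
Suppose the protocol has cost $C$, and let $S$ be a random $\delta$-fraction of the decoys. If the vertices of $S$ never spoke, then the $\Theta(\delta n)$ edges from $u$ to $S$ would be private. Vertex $u$ does not know $S$, so it cannot leave these edges out of its sketches. We would then have a true disjointness instance of size $\delta n$, which a typical vertex cannot solve if $C/n\ll\delta n$.

Of course, $S$ does speak. It sends about $\delta C$ bits, which is more than enough to cancel the noise of any one vertex. So we cannot argue about one vertex at a time.

\subsubsection{The Final Attempt: Guessing and Counting}
We allow the vertices of $S$ to say anything. They have only $2^{\delta C}$ choices, so this inflates the total probability of all transcripts from $1$ to at most $2^{\delta C}$.

Now take a transcript that yields a valid MIS $I$. By the disjointness argument, almost every principal vertex stays consistent with it, with nearly the same probability, if we give the vertex one more hidden edge. So we can add a sparse set of hidden edges inside $I$ and keep the transcript plausible. Summing over these additions multiplies the weight of the transcript by $2^{\Omega(n)}$. Hence the successful transcripts have probability at most $2^{\delta C-\Omega(n)}$.

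The two conditions $C/n\ll\delta n$ and $\delta C\ll n$ balance at $\delta=n^{-1/2}$ and $C\approx n^{3/2}$.

%======================================================================
\section{A Hard Distribution and its Properties}\label{sec:dist}

Both of our results follow from one communication lower bound.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$ and all $1\le\alpha\le n^{1/11}$. There is a distribution $\cG$ over graphs on $[n]$, connected with probability $1-o(1)$, such that for each of the tasks
\begin{enumerate}[label=(\alph*),nosep]
\item finding an MIS,
\item finding an $\alpha$-approximate minimum vertex cover,
\item finding an $\alpha$-approximate maximum matching,
\end{enumerate}
every deterministic protocol of cost at most $c\,n^{3/2}/\alpha^5$ succeeds on $G\sim\cG$ with probability at most $1/10$.
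\end{theorem}

\begin{proof}[Proof of Result~\ref{res:main}]
For MIS and maximal matching, take $\alpha=2$. Suppose that on every connected graph, an $r$-round algorithm with $s$-bit messages succeeds with probability $2/3$ and sends at most $M$ messages in expectation. By Markov's inequality, on $G\sim\cG$ it is correct and sends at most $12M$ messages with probability at least $(1-o(1))\cdot 7/12$. Fix its random bits so that this remains true. Apply Lemma~\ref{lem:sim} with $k=n$, and stop the simulation when it exceeds the bound of the lemma for $12M$ messages. Theorem~\ref{thm:main} gives
\[
(n+M)\cdot(s+\log(nr))=\Omega(n^{3/2}/\alpha^5).
\]
Now $s+\log(nr)=O(\log n)$, while $n^{3/2}/\alpha^5\ge n^{23/22}$. Hence $M=\Omega(n^{3/2}/(\alpha^5\log n))$.
\end{proof}

\begin{proof}[Proof of Result~\ref{res:ncc}]
Put the distribution of Theorem~\ref{thm:main}, with $\alpha=2$, on the first $k$ vertices and leave the others isolated. The arboricity is at most $k$. In $r\le n$ rounds, the first $k$ vertices send and receive $O(kr\log n)$ messages. (If the model drops messages sent to an overloaded vertex, the coordinator drops them by a fixed rule.) After fixing the random bits, Lemma~\ref{lem:sim} and Theorem~\ref{thm:main} give $k\log n+kr\log^2 n=\Omega(k^{3/2})$. Since $k\ge\log^5 n$, it follows that $r=\Omega(\sqrt k/\log^2 n)$.
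\end{proof}

The rest of the paper proves Theorem~\ref{thm:main}. We fix the parameters
\begin{equation}\label{eq:params}
\eps=\frac{1}{400\alpha},\qquad p=\frac{\eps}{n},\qquad \delta=\frac1{\sqrt n},\qquad C=\frac{\eps^5n^{3/2}}{1000}.
\end{equation}
For large $n$ we have $n^{-1/10}\le\eps\le 1/400$. We also fix one of the three tasks and a deterministic protocol of cost at most $C$. Thus the constant in the theorem is $c=10^{-3}\cdot400^{-5}$.

\subsection{The Hard Distribution}

\begin{Distribution}\label{dist:G}
\textbf{The distribution $\cG$.}
\begin{enumerate}[label=(\arabic*),nosep]
\item Let the set $F$ of \textbf{decoys} be an $\eps^2$-sample of $[n]$. The vertices of $A=[n]\setminus F$ are \textbf{principal}.
\item Join every two decoys.
\item Join each principal vertex to each decoy independently with probability $1/3$.
\item Join each pair of principal vertices independently with probability $p/(1+p)$. These edges form the \textbf{hidden graph} $Y$.
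\end{enumerate}
\end{Distribution}

Call the outcome \textbf{typical} if
\begin{enumerate}[label=(T\arabic*),nosep]
\item $|F|\le2\eps^2n$;
\item every decoy has at most $0.4n$ principal neighbors; and
\item $|Y|\le\eps n$, and $Y$ contains a matching with at least $\eps n/3$ edges.
\end{enumerate}

\begin{claim}\label{clm:typical}
The outcome is typical with probability at least $0.97$, and $G$ is connected with probability $1-o(1)$.
\end{claim}
\begin{proof}
By Chernoff and union bounds, the following hold with probability $1-o(1)$: $\eps^2n/2\le|F|\le2\eps^2n$, property (T2) holds, and every principal vertex has a decoy neighbor. The last property implies that $G$ is connected.

Given (T1), the expectation of $|Y|$ lies between $0.49\eps n$ and $0.5\eps n$. So $0.45\eps n\le|Y|\le\eps n$ with probability $1-o(1)$. The expected number of hidden edges that touch another hidden edge is at most $(n^2/2)\cdot p\cdot2np=\eps^2n$. By Markov's inequality, this number exceeds $0.1\eps n$ with probability at most $10\eps\le1/40$. The other hidden edges form a matching.
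\end{proof}

We treat the three tasks together by viewing the output as a set of claims about $Y$. From $A$ and the transcript, define two sets $Q^+,Q^-\subseteq\binom A2$ as follows.
\begin{itemize}[nosep]
\item In task (a), let $I$ be the set of principal vertices in the output. In task (b), let $I$ be the set of principal vertices outside the output. In both tasks, $Q^+=\emptyset$ and $Q^-=\binom I2$.
\item In task (c), $Q^+$ is the set of output pairs that lie inside $A$, and $Q^-=\emptyset$.
\end{itemize}

\begin{claim}\label{clm:cert}
If the outcome is typical and the output is correct, then
\begin{equation}\label{eq:cert}
Q^+\subseteq Y,\qquad Q^-\cap Y=\emptyset,\qquad\text{and}\qquad |Q^+|+p\,|Q^-|\ge25\eps^2n.
\end{equation}
\end{claim}
\begin{proof}
The first two conditions follow from correctness. We check the third.

An MIS contains at most one decoy. It therefore contains every principal vertex that has no hidden edge and is not adjacent to that decoy. So in task (a), $|I|\ge n-2\eps^2n-2\eps n-0.4n\ge n/2$. In task (b), there is a cover of size at most $|F|+|Y|\le2\eps n$. So the output has size at most $2\alpha\eps n=n/200$, and again $|I|\ge n/2$. In both cases $p|Q^-|\ge pn^2/9=\eps n/9\ge25\eps^2n$.

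In task (c), the output has at least $\eps n/(3\alpha)=400\eps^2n/3$ edges. At most $|F|\le2\eps^2n$ of them touch a decoy, so $|Q^+|\ge25\eps^2n$.
\end{proof}

\subsection{Another Way of Sampling from the Hard Distribution}\label{sec:silent}

Let $S$ be a $(3\delta/\eps^2)$-sample of $F$, drawn independently of the edges. This is well defined, as $3\delta/\eps^2\le3n^{-3/10}\le1$. We call the decoys in $S$ \textbf{silent}. The set $S$ exists only in the analysis and has no effect on the protocol. Split the neighborhood of each $u\in A$ into
\[
R_u=N(u)\cap(F\setminus S),\qquad P_u=N(u)\cap S,\qquad Y_u=N(u)\cap A .
\]
We think of $P_u$ as the private noise of $u$, and of
\[
\omega=\big(A,\;S,\;(R_u)_{u\in A}\big)
\]
as public. For $q>0$, let $\nu_q$ be the distribution over graphs on $A$ in which each pair is an edge independently with probability $q/(1+q)$. That is,
\begin{equation}\label{eq:nu}
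\nu_q(Y)=\frac{q^{|Y|}}{(1+q)^{K}},\qquad\text{where }K=\binom{|A|}2 .
\end{equation}
We can sample $\omega$ first and the rest of the graph afterwards, and the following is immediate from Distribution~\ref{dist:G}.

\begin{observation}\label{obs:indep}
Conditioned on $\omega$, the neighborhoods of the decoys outside $S$ are fixed. Moreover, $Y\sim\nu_p$, each $P_u$ is a $(1/3)$-sample of $S$, and $Y$ and all the sets $P_u$ are mutually independent.
\end{observation}

\subsection{Distribution of Input and Messages}\label{sec:weights}

All definitions in this subsection are relative to a fixed $\omega$.

\begin{definition}[Admissible transcripts]
A transcript $\tau$ is \textbf{admissible} if
\begin{enumerate}[label=(\roman*),nosep]
\item all the coordinator's moves in $\tau$ follow the protocol, and it stops at the end of $\tau$;
\item every decoy outside $S$ is consistent with $\tau$; and
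\item $\tau$ has at most $\eps^2n$ exchanges with silent decoys.
\end{enumerate}
\end{definition}
Note that we do not ask the silent decoys to be consistent with $\tau$.

\begin{claim}\label{clm:adm}
The transcript of the protocol is admissible with probability at least $0.99$.
\end{claim}
\begin{proof}
Conditions (i) and (ii) always hold. Fixing $A$ and $G$ fixes the transcript, and each decoy is still silent with probability $3\delta/\eps^2$. So the expected number of exchanges with $S$ is at most $3\delta C/\eps^2=0.003\,\eps^3n$. Markov's inequality completes the proof.
\end{proof}

For $u\in A$, a local transcript $t$, and a set $X\subseteq A\setminus\{u\}$, define
\[
g_u(t,X)=\Pr_{P}\big[R_u\cup P\cup X\in\cA_u(t)\big],\qquad\text{where $P$ is a $(1/3)$-sample of $S$.}
\]
This is the probability that $u$ is consistent with $t$ when its hidden neighbors are $X$ and its private noise is drawn afresh. For a transcript $\tau$ and any graph $Y$ on $A$, with neighborhoods $Y_u$, define the \textbf{weight}
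\[
w_\tau(Y)=\prod_{u\in A}g_u(\tau_u,Y_u).
\]

\begin{definition}[Fragile pairs]
Let $u,y\in A$ be distinct. The ordered pair $(u,y)$ is \textbf{fragile} for $(\tau,Y)$ if $y\notin Y_u$ and
\[
g_u(\tau_u,Y_u\cup\{y\})<(1-\eps)\cdot g_u(\tau_u,Y_u).
\]
\end{definition}

\begin{definition}[Good pairs]
A pair $(\tau,Y)$ is \textbf{good} if $\tau$ is admissible, \eqref{eq:cert} holds, $|Y|\le\eps n$, and at most $2\eps n^2$ ordered pairs are fragile for $(\tau,Y)$.
\end{definition}

\subsection{Proof of Theorem~\ref{thm:main} from Two Lemmas}

In both lemmas, $\tau$ is the transcript of the protocol and $Y$ is the hidden graph of its input. We prove them in Sections~\ref{sec:fragile} and~\ref{sec:count}.

\begin{lemma}[``Few edges are ruled out locally'']\label{lem:fragile}
With probability $1-o(1)$, at most $2\eps n^2$ ordered pairs are fragile for $(\tau,Y)$.
\end{lemma}

\begin{lemma}[``Good pairs are unlikely'']\label{lem:count}
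For every $\omega$, we have $\Pr[(\tau,Y)\text{ is good}\mid\omega]\le e^{-3\eps^2n}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the output is correct, the outcome is typical, the transcript is admissible, and at most $2\eps n^2$ pairs are fragile. Then $(\tau,Y)$ is good by Claim~\ref{clm:cert}. By Claims~\ref{clm:typical} and~\ref{clm:adm} and the two lemmas, the output is therefore correct with probability at most
\[
0.03+0.01+o(1)+e^{-3\eps^2n}\le1/10 .\qedhere
\]
\end{proof}

%======================================================================
\section{Few Edges are Ruled Out Locally}\label{sec:fragile}

We first prove a statement about one player and one fixed local transcript. Its error probability is exponentially small, so we can then take a union bound over all short local transcripts.

\subsection{A Lemma for a Single Player}

The next lemma is a variant of Razborov's corruption lemma~\cite{Raz92}, for the distribution used in~\cite{BJKS04}. The original bounds the effect of adding a random element, on average. We need the effect to be small for almost every element, so we give a full proof.

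Let $U$ be a set of size $k\ge1$. Draw $P\subseteq S\subseteq U$ by placing each element independently
\begin{equation}\label{eq:PS}
\text{in $P$ with probability $\tfrac14$,\quad in $S\setminus P$ with probability $\tfrac12$,\quad outside $S$ with probability $\tfrac14$.}
\end{equation}
Given $S$, the set $P$ is a $(1/3)$-sample of $S$. Fix a family $\cX$ of subsets of $U$. For $j\in U\setminus S$, put
\[
g(S)=\Pr[P\in\cX\mid S],\qquad g(S,j)=\Pr[P\cup\{j\}\in\cX\mid S].
\]
Say that $j$ is \emph{fragile for $S$} if $j\notin S$ and $g(S,j)<(1-\eps)g(S)$.

\begin{lemma}\label{lem:single}
Let $\beta>0$, and let $\cB$ be the family of sets $S\subseteq U$ that have at least $\beta k$ fragile elements. Then
\[
\Pr[P\in\cX\text{ and }S\in\cB]\le\exp(-\eps^2\beta^2k/2).
\]
\end{lemma}
\begin{proof}
Let $\cE$ be the event in the statement. Assume that $\rho=\Pr[\cE]>0$, and put $\Lambda=\ln(1/\rho)$. We generate $(P,S)$ from independent uniform bits $(D_j,B_j)_{j\in U}$:
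\begin{itemize}[nosep]
\item if $D_j=0$, then $j\in S$, and $j\in P$ exactly when $B_j=1$;
\item if $D_j=1$, then $j\notin P$, and $j\in S$ exactly when $B_j=1$.
\end{itemize}
This gives the distribution~\eqref{eq:PS}.

\paragraph{Step 1: the bits $B_j$ stay nearly unbiased.}
Let $\theta_j=\big|\Pr[B_j=1\mid D,\cE]-\frac12\big|$, which is a function of $D$. Conditioning on $\cE$ moves the distribution of $(D,B)$ by exactly $\Lambda$ in KL divergence. By Fact~\ref{fact:kl}, $\sum_j\Ex[2\theta_j^2\mid\cE]\le\Lambda$. By Cauchy--Schwarz,
\begin{equation}\label{eq:bias}
\sum_{j\in U}\Ex[\theta_j\mid\cE]\le\sqrt{k\Lambda/2}.
\end{equation}

\paragraph{Step 2: rewriting the bias.}
Fix $j$, and let $D_{-j}$ denote $D$ without its $j$-th bit. Given $D_{-j}$, the sets $P\setminus\{j\}$ and $S\setminus\{j\}$ depend on disjoint sets of bits of $B$, so they are independent. Define the following functions of $D_{-j}$:
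\begin{align*}
a_0&=\Pr[P\setminus\{j\}\in\cX\mid D_{-j}], & a_1&=\Pr[P\cup\{j\}\in\cX\mid D_{-j}],\\
b_0&=\Pr[S\setminus\{j\}\in\cB\mid D_{-j}], & b_1&=\Pr[S\cup\{j\}\in\cB\mid D_{-j}].
\end{align*}
Given $D_{-j}$ and $B_j=x$, the probability of $\cE$ is $a_xb_1$ if $D_j=0$, and $a_0b_x$ if $D_j=1$. Hence
\begin{align}
\rho\cdot\Ex[\theta_j\mid\cE]
&=\frac12\sum_{d}\big|\Pr[D=d,B_j=1,\cE]-\Pr[D=d,B_j=0,\cE]\big|\nonumber\\
&=\frac18\,\Ex_{D_{-j}}\big[\,|a_1-a_0|\,b_1+a_0\,|b_1-b_0|\,\big].\label{eq:theta}
\end{align}

\paragraph{Step 3: a fragile element forces a bias.}
Let
\[
b^*=\Pr\big[S\setminus\{j\}\in\cB\text{ and $j$ is fragile for }S\setminus\{j\}\;\big|\;D_{-j}\big],
\]
so that $0\le b^*\le b_0$. Writing $z_+=\max(z,0)$, we have
\begin{equation}\label{eq:point}
(a_0-a_1)\,b^*\le(a_0-a_1)_+\,b_0\le|a_1-a_0|\,b_1+a_0\,|b_1-b_0| .
\end{equation}
The pair $(P\setminus\{j\},S\setminus\{j\})$ is distributed as $(P,S)$ conditioned on $j\notin S$, an event of probability $1/4$. Using the independence from Step~2 and then the definition of fragility,
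\begin{align*}
\Ex_{D_{-j}}[(a_0-a_1)\,b^*]
&=4\,\Ex\big[\one[S\in\cB,\ j\text{ is fragile for }S]\cdot(g(S)-g(S,j))\big]\\
&\ge4\eps\,\Ex\big[\one[S\in\cB,\ j\text{ is fragile for }S]\cdot g(S)\big]\\
&=4\eps\,\Pr[\cE\text{ and $j$ is fragile for }S].
\end{align*}
With~\eqref{eq:theta} and~\eqref{eq:point}, this gives $\eps\Pr[j\text{ is fragile for }S\mid\cE]\le2\,\Ex[\theta_j\mid\cE]$. Under $\cE$ there are at least $\beta k$ fragile elements. Summing over $j$ and using~\eqref{eq:bias}, we get $\eps\beta k\le\sqrt{2k\Lambda}$. Thus $\Lambda\ge\eps^2\beta^2k/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fragile}}

Let $\ell=C/(\eps n)=\eps^4\sqrt n/1000$. At most $\eps n$ players take part in more than $\ell$ exchanges, and they are the first entry of at most $\eps n^2$ fragile pairs. Call a vertex $u$ \emph{bad} if it is principal, it takes part in at most $\ell$ exchanges, and $(u,y)$ is fragile for more than $\eps n$ vertices $y$. If no vertex is bad, then there are at most $2\eps n^2$ fragile pairs. So it suffices to show that each $u$ is bad with probability $\exp(-\Omega(n^{1/10}))$.

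Fix $u$, and condition on $u\in A$ throughout.

\paragraph{A test set that looks like $S$.}
Using fresh randomness, let $T$ be a $\lambda$-sample of $A\setminus(Y_u\cup\{u\})$, where
\[
\lambda=\frac{\delta(1+p)}{1-\eps^2}\in[\delta,1].
\]
Each $j\ne u$ lies in exactly one of the sets $P_u$, $S\setminus P_u$, $T$, $R_u$, $Y_u$, or in none of them. These outcomes are independent for different $j$. The first three have probabilities
\[
\eps^2\cdot\frac{3\delta}{\eps^2}\cdot\frac13=\delta,\qquad
\eps^2\cdot\frac{3\delta}{\eps^2}\cdot\frac23=2\delta,\qquad
(1-\eps^2)\cdot\frac1{1+p}\cdot\lambda=\delta .
\]
Let $U=S\cup T$ and $k=|U|$. It follows that, conditioned on $(U,R_u,Y_u)$, the pair $(P_u,S)$ has exactly the distribution~\eqref{eq:PS} on $U$.

\paragraph{Two unlikely events.}
The number $k$ is binomial with parameters $n-1$ and $4\delta$. So
\begin{equation}\label{eq:k}
2\sqrt n\le k\le8\sqrt n
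\end{equation}
except with probability $\exp(-\Omega(\sqrt n))$.

Next, fixing $A$, $G$ and $S$ determines whether $u$ is bad and which pairs $(u,y)$ are fragile. Each such $y$ then joins $T$ independently with probability $\lambda\ge\delta$. So the probability that $u$ is bad, and yet fewer than $\eps\sqrt n/2$ of these vertices $y$ lie in $T$, is at most $\exp(-\eps\sqrt n/8)$.

Outside these two events, if $u$ is bad then $(u,y)$ is fragile for at least $\eps k/16$ vertices $y\in T$.

\paragraph{A union bound over local transcripts.}
Condition on $(U,R_u,Y_u)$ satisfying~\eqref{eq:k}. For a local transcript $t$, define
\[
\cX_t=\{P\subseteq U: R_u\cup P\cup Y_u\in\cA_u(t)\}.
\]
This family does not depend on how $U$ is split into $S$ and $T$. For $\cX=\cX_t$, the functions of Lemma~\ref{lem:single} are $g(S)=g_u(t,Y_u)$ and $g(S,y)=g_u(t,Y_u\cup\{y\})$ for $y\in T=U\setminus S$.

Suppose that $\tau_u=t$ and that $(u,y)$ is fragile for at least $\eps k/16$ vertices $y\in T$. Then $P_u\in\cX_t$, and $S$ has at least $\eps k/16$ fragile elements with respect to $\cX_t$. By Lemma~\ref{lem:single} with $\beta=\eps/16$, this has probability at most
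\[
\exp(-\eps^4k/512)\le\exp(-\eps^4\sqrt n/256).
\]
There are at most $2\cdot4^{\ell}$ local transcripts with at most $\ell$ exchanges. The probability that this happens for at least one of them is at most
\[
2\exp\Big(\eps^4\sqrt n\,\Big(\frac{\ln4}{1000}-\frac1{256}\Big)\Big)\le2\exp(-\eps^4\sqrt n/400)\le2\exp(-n^{1/10}/400).
\]
Adding the probabilities of the two unlikely events completes the proof.\qed

%======================================================================
\section{Good Pairs are Unlikely}\label{sec:count}

We now prove Lemma~\ref{lem:count}. Fix $\omega$ for the whole section. We bound the total weight of the admissible transcripts from above, and then from below in terms of the probability of a good pair. The argument is in the spirit of the partition bound~\cite{JK10}.

\subsection{The Total Weight is Small}

\begin{claim}\label{clm:upper}
For every graph $Y$ on $A$:
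\begin{enumerate}[label=(\roman*),nosep]
\item for every $\tau$, the probability given $\omega$ and $Y$ that the transcript equals $\tau$ is at most $w_\tau(Y)$;
\item $\sum_{\tau\text{ admissible}}w_\tau(Y)\le2^{\eps^2n}$.
\end{enumerate}
\end{claim}
\begin{proof}
By Observation~\ref{obs:indep}, $w_\tau(Y)$ is the probability, over the sets $P_u$, that all principal vertices are consistent with $\tau$. This is necessary for the transcript to equal $\tau$, which proves (i).

For (ii), fix the sets $P_u$, and consider the admissible transcripts with which all principal vertices are consistent. Take two distinct ones. Neither is a prefix of the other, because the coordinator stops at the end of each. In the first exchange where they differ, the coordinator makes the same move, so the replies differ. All players outside $S$ are consistent with both transcripts, so this reply comes from a silent decoy.

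Hence the strings of replies from $S$ in these transcripts are distinct and form a prefix-free set. They have length at most $\eps^2n$, so there are at most $2^{\eps^2n}$ of them. Taking the expectation over the sets $P_u$ gives (ii).
\end{proof}

\subsection{Adding a Matching to the Hidden Graph}

We will add edges that form a matching, so that each vertex gains at most one neighbor. For a graph $H$ with edge weights $x_e\ge0$, let
\[
\Phi(H)=\sum_{Y'\text{ a matching in }H}\ \prod_{e\in Y'}x_e,
\]
where the empty matching contributes $1$.

\begin{claim}\label{clm:poly}
Suppose that for each edge of $H$, the other edges that touch it have total weight at most $\eta\le1$. Then $\Phi(H)\ge\prod_{e\in H}(1+(1-\eta)x_e)$.
\end{claim}
\begin{proof}
We use induction on the number of edges. Let $e\in H$ and $H'=H\setminus\{e\}$. The matchings of $H'$ that contain a given edge $f$ have total weight at most $x_f\Phi(H')$. So the matchings of $H'$ that avoid both endpoints of $e$ have total weight at least $(1-\eta)\Phi(H')$. Hence $\Phi(H)\ge\Phi(H')\cdot(1+(1-\eta)x_e)$.
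\end{proof}

For a good pair $(\tau,Y)$, let $H(\tau,Y)$ be the set of all $\{u,v\}\in\binom A2\setminus Y$ such that neither $(u,v)$ nor $(v,u)$ is fragile. By the definition of fragility, every matching $Y'\subseteq H(\tau,Y)$ satisfies
\begin{equation}\label{eq:add}
w_\tau(Y\cup Y')\ge(1-\eps)^{2|Y'|}\cdot w_\tau(Y).
\end{equation}
Give the pairs of $H(\tau,Y)$ the weights
\[
x_e=\begin{cases}2(1-\eps)^2p&\text{if }e\in Q^-,\\ (1-\eps)^2p&\text{otherwise.}\end{cases}
\]

\begin{claim}\label{clm:gain}
If $(\tau,Y)$ is good, then $\ln\Phi(H(\tau,Y))\ge pK+p|Q^-|-13\eps^2n$.
\end{claim}
\begin{proof}
Write $H=H(\tau,Y)$. Each edge touches fewer than $2n$ others, and each weight is at most $2p$. So Claim~\ref{clm:poly} applies with $\eta=4\eps$. For $0\le z\le2p$ we have $\ln(1+z)\ge(1-\eps)z$. Therefore
\[
\ln\Phi(H)\ge(1-\eps)^3(1-4\eps)\cdot p\,(|H|+|H\cap Q^-|)\ge(1-7\eps)\cdot p\,(|H|+|H\cap Q^-|).
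\]
At most $2\eps n^2+|Y|\le3\eps n^2$ pairs of $\binom A2$ are missing from $H$. Hence
\[
K+|Q^-|-6\eps n^2\le|H|+|H\cap Q^-|\le n^2 .
\]
It follows that $\ln\Phi(H)\ge pK+p|Q^-|-13\eps pn^2$, and $pn^2=\eps n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:count}}

We compare $\nu_p$ with the denser distribution $\nu_{2p}$. Fix an admissible $\tau$, which also fixes $Q^+$ and $Q^-$. Call $(Y,Y')$ a \emph{splitting} of a graph $Z$ on $A$ if $(\tau,Y)$ is good, $Y'$ is a matching in $H(\tau,Y)$, and $Z=Y\cup Y'$.

In a splitting, $Y$ and $Y'$ are disjoint. By~\eqref{eq:cert}, the edges of $Q^+$ must lie in $Y$, and the edges of $Z\cap Q^-$ must lie in $Y'$. So if $Z$ has a splitting $(Y,Y')$, then the number of its splittings is at most
\[
2^{|Z|-|Q^+|-|Z\cap Q^-|}=2^{|Y|+|Y'|-|Q^+|-|Y'\cap Q^-|}.
\]
Distributing the term of each $Z$ among its splittings, we obtain
\begin{equation}\label{eq:split}
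\sum_Z\nu_{2p}(Z)\,w_\tau(Z)\ \ge\sum_{Y:\,(\tau,Y)\text{ good}}\ \sum_{Y'}\ \frac{\nu_{2p}(Y\cup Y')\,w_\tau(Y\cup Y')}{2^{|Y|+|Y'|-|Q^+|-|Y'\cap Q^-|}},
\end{equation}
where $Y'$ ranges over the matchings in $H(\tau,Y)$. By~\eqref{eq:nu} and~\eqref{eq:add}, the summand on the right is at least
\[
\nu_p(Y)\,w_\tau(Y)\cdot2^{|Q^+|}\cdot\Big(\frac{1+p}{1+2p}\Big)^{K}\cdot\prod_{e\in Y'}x_e .
\]
Since $1+2p\le(1+p)^2$, we have $\big(\frac{1+p}{1+2p}\big)^K\ge e^{-pK}$. By Claim~\ref{clm:gain} and then~\eqref{eq:cert}, the sum over $Y'$ is therefore at least $\nu_p(Y)\,w_\tau(Y)$ times
\[
\exp\big(|Q^+|\ln2+p|Q^-|-13\eps^2n\big)\ \ge\ \exp\big((25\ln2-13)\,\eps^2n\big)\ \ge\ e^{4\eps^2n}.
\]
We now sum~\eqref{eq:split} over all admissible $\tau$:
\begin{align*}
e^{4\eps^2n}\cdot\Pr[(\tau,Y)\text{ is good}\mid\omega]
&\le e^{4\eps^2n}\sum_{(\tau,Y)\text{ good}}\nu_p(Y)\,w_\tau(Y)
&&\text{(Observation~\ref{obs:indep}, Claim~\ref{clm:upper}(i))}\\
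&\le\sum_Z\nu_{2p}(Z)\sum_{\tau\text{ admissible}}w_\tau(Z)
&&\text{(by~\eqref{eq:split} and the above)}\\
&\le2^{\eps^2n}.
&&\text{(Claim~\ref{clm:upper}(ii))}
\end{align*}
This proves Lemma~\ref{lem:count}, and with it Theorem~\ref{thm:main}.\qed

%======================================================================
\appendix

%======================================================================
\section{A Matching Protocol for the Hard Distribution}\label{app:tight}

The following shows that the exponent $3/2$ cannot be improved using Distribution~\ref{dist:G}.

\begin{proposition}
For constant $\alpha$, there is a protocol of cost $O(n^{3/2}\log^2n)$ that finds an MIS of $G\sim\cG$ with probability $1-o(1)$.
\end{proposition}
\begin{proof}
With probability $1-o(1)$, the decoys are exactly the vertices of degree above $n/4$. So each player can determine its class and report it to the coordinator.

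Split $[n]$ into $O(\sqrt n)$ blocks of size at most $\sqrt n$. For each ordered pair of blocks $(I,J)$, consider the $I\times J$ submatrix of the adjacency matrix, over $\mathbb F_2$. With probability $1-o(1)$, each such submatrix has at most $2\log n$ entries that are hidden edges. Fix a linear map $L\colon\mathbb F_2^{I\times J}\to\mathbb F_2^{O(\log^2n)}$ that is injective on matrices with at most $2\log n$ nonzero entries. A random linear map has this property by a union bound.

Each principal vertex in $I$ sends the image under $L$ of its row, and each decoy in $J$ sends the image of its column. In the sum of these images, the entries in $(I\cap A)\times(J\cap F)$ cancel. What remains comes from $(I\cap A)\times(J\cap A)$ and $(I\cap F)\times(J\cap F)$. The coordinator knows the second part, because $F$ is a clique, and so it recovers the first.

Each player sends $O(\sqrt n)$ images in total, and the coordinator learns $Y$. It outputs a maximal independent set of the graph $(A,Y)$. With probability $1-o(1)$ this set has at least $n/2$ vertices. It is independent of the edges between $A$ and $F$, so with probability $1-o(1)$ it dominates every decoy, and is then an MIS of $G$.
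\end{proof}

%======================================================================
\section{List of Variables in the Main Proofs}\label{app:list}

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|}
\hline
\textbf{Variable} & \textbf{Meaning}\\
\hline
$A$, $F$, $S$ & principal vertices, decoys, silent decoys\\
$Y$, $K$ & the hidden graph, and the number of pairs in $A$\\
$Y_u$, $R_u$, $P_u$ & the neighbors of $u$ in $A$, in $F\setminus S$, and in $S$\\
$\omega$ & the public data $(A,S,(R_u)_{u\in A})$\\
$\tau$, $\tau_u$ & the transcript, and the local transcript of $u$\\
$\cA_u(t)$ & the neighborhoods with which $u$ is consistent with $t$\\
$g_u$, $w_\tau$ & the probability that $u$, or all of $A$, is consistent under fresh private noise\\
$Q^+$, $Q^-$ & the pairs that the output claims to be edges, and to be non-edges\\
$T$, $U$ & the test set for a fixed vertex $u$, and $S\cup T$\\
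\hline
\end{tabular}
\end{center}

%======================================================================
\section{Background on Information Theory and Concentration}\label{app:info}

We write $\mathbb D(\mu\,\|\,\nu)=\sum_z\mu(z)\ln(\mu(z)/\nu(z))$ for the KL divergence. See~\cite{CT06} for the following properties.

\begin{fact}\label{fact:kl}
\leavevmode
\begin{enumerate}[label=(\roman*),nosep]
\item If $\mu$ is $\nu$ conditioned on an event $\cE$, then $\mathbb D(\mu\,\|\,\nu)=\ln(1/\nu(\cE))$.
\item If $\mu$ and $\nu$ are distributions of $(D,B_1,\ldots,B_k)$, and under $\nu$ the $B_j$ are independent of each other and of $D$, then
\[
\mathbb D(\mu\,\|\,\nu)\ge\sum_{j=1}^k\ \Ex_{D\sim\mu}\ \mathbb D\big(\mu(B_j\mid D)\,\|\,\nu(B_j)\big).
\]
\item (Pinsker's inequality.) A bit that equals $1$ with probability $q$ has divergence at least $2(q-\frac12)^2$ from a uniform bit.
\end{enumerate}
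\end{fact}

\begin{fact}[Chernoff bounds]
Let $X$ be a sum of independent $\{0,1\}$-valued random variables with mean $\mu$. Then $\Pr[X\le\mu/2]\le e^{-\mu/8}$, and $\Pr[|X-\mu|\ge\gamma\mu]\le2e^{-\gamma^2\mu/3}$ for $0<\gamma\le1$. Also, $\Pr[X\ge t]\le(e\mu/t)^t$ for $t>\mu$.
\end{fact}

\end{document}
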